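# Rates of convergence to the stationary measures of the KPZ equation with boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the speed at which the Kardar–Parisi–Zhang equation with Neumann boundary conditions becomes stationary in the maximal current phase. On an interval of length $L$, the total variation mixing time from the worst initial condition has order $L^{3/2}$. Solutions driven by the same noise can stay far apart until that time, after which they all merge at an almost sure exponential rate of order $1/L$. On the half-line, starting from a Brownian motion with negative drift, we prove convergence to the stationary measure predicted by Barraquand and Corwin, and show that the local Wasserstein distance to it is $t^{-2/3+o(1)}$. The proofs combine total positivity with the Brownian description of the stationary measures.

## 1. Introduction

The stationary measures of the KPZ equation in a domain with boundary are now known explicitly. Barraquand and Corwin [BC23] constructed them on the half-line and conjectured which initial data converge to which measure. On an interval they were identified in [CK24, BLD22, BKWW23, DGR]. These descriptions are static: they do not say how long one must wait to see them.

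The expected answer goes back to [KPZ86]. An interface of length $L$ should forget its initial shape after a time of order $L^{3/2}$. With boundaries, this is the prediction for the maximal current phase, in which neither wall pins the associated polymer. We prove it in total variation, uniformly over initial data. We also find the rate at which solutions with the same noise merge, and the exponent of convergence on the half-line.

### 1.1. Open KPZ equation

Let $\xi$ be a space-time white noise. The open KPZ equation on $[0,L]$ with parameters $u,v\in\mathbb R$ is
$$\partial_t h=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi,\qquad \partial_xh|_{x=0}=u,\quad \partial_xh|_{x=L}=-v .$$
By definition $h=\log Z$, where $\partial_tZ=\frac12\partial_x^2Z+Z\xi$, with $\partial_xZ=(u-\frac12)Z$ at $0$ and $\partial_xZ=-(v-\frac12)Z$ at $L$. The process $h_t-h_t(0)$ is Markov and has a unique stationary measure $\mathcal P^L_{u,v}$. The maximal current phase, including its boundary, is the region $u,v\ge0$.

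#### 1.1.1. Mixing and synchronization

Write $\operatorname{osc}f=\sup f-\inf f$, and set
$$d_L(t)=\sup_{h_0}\big\|\mathrm{Law}(h_t-h_t(0))-\mathcal P^L_{u,v}\big\|_{TV},\qquad \Delta_t=\sup_{h_0,h_0'}\operatorname{osc}(h_t-h'_t).$$
The suprema run over all continuous initial data, and $h,h'$ are driven by the same noise.

**Theorem 1.1 (Mixing).** There are absolute constants $c,C,L_0>0$ such that the following holds for $L\ge L_0$ and $u,v\in[0,\sqrt L]$.

1. For all $t\ge0$, $\ d_L(t)\le Ce^{-ct/L^{3/2}}$.
2. For each $\varepsilon>0$ there is $\delta>0$ such that $d_L(\delta L^{3/2})\ge1-\varepsilon$ for all large $L$.

In particular, for every $\varepsilon\in(0,1)$ the $\varepsilon$-mixing time has order $L^{3/2}$.

**Theorem 1.2 (Synchronization).** In the same range of parameters, the following holds.

1. For $t\ge CL^{3/2}$, $\ \mathbb P(\Delta_t>e^{-ct/L})\le e^{-ct/L^{3/2}}$.
2. For each $\varepsilon>0$ there is $\delta>0$ such that $\mathbb P(\Delta_{\delta L^{3/2}}\ge\sqrt L)\ge1-\varepsilon$ for all large $L$.
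3. The limit $\kappa=-\lim_{t\to\infty}t^{-1}\log\Delta_t$ exists almost surely, is deterministic, and satisfies $c/L\le\kappa\le C/L$.

So the almost sure rate $\kappa$ does not determine the mixing time. At times of order $L^{3/2}$, the diameter $\Delta_t$ falls from above $\sqrt L$ to below $e^{-c\sqrt L}$.

#### 1.1.2. Relation to previous work

For fixed $L$, uniqueness of the stationary measure and convergence to it are due to [KM22, Par22]. Contraction arguments for the Hopf–Cole solution go back to Sinai [Sin91], and Rosati [Ros22] formulated them through Birkhoff's theorem. These works do not give the dependence on $L$. The scale $L^{3/2}$ has appeared in estimates of the variance of the stationary height, on the torus [DGK23] and in the open maximal current phase [CDZ25].

For the open exclusion process, the mixing time $N^{3/2}$ was conjectured in [GNS23]. It was proved for TASEP in [Sch23, SS22], and the other phases of TASEP were treated in [ES22]. Ferrari and Schmid [FS25] treated ASEP near the triple point, with logarithmic losses in the scaling that leads to the KPZ equation. Those proofs couple configurations until they coincide. Distinct KPZ solutions with the same noise never coincide, and the rate $\kappa$ has no counterpart there.

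#### 1.1.3. Ideas in the proof of Theorems 1.1 and 1.2

We first show that $\Delta_t\lesssim\sqrt L$ by time $L^{3/2}$. To do so we make one wall attractive with strength $\theta$, which speeds up growth by at least $\theta^2/2$. A minimum principle turns this excess into a decrease of $\Delta_t$. This is a continuum form of the comparison of currents in [GNS23, FS25].

Next we show that polymers starting and ending in a small macroscopic window coalesce. For this we sandwich them between jointly stationary solutions on the line, as was done for last passage percolation in [BBS21].

Finally we force all polymers through that window. The stationary measure contains an independent Brownian motion, so it has a tall bump over the window with some probability $p>0$ that does not depend on $L$. Once the event $\Delta_t\le M\sqrt L$ occurs it persists, so by waiting we can make its failure probability smaller than $p$. Then, with positive probability, *every* solution has the bump.

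### 1.2. Half-space KPZ equation

Consider the equation on $[0,\infty)$ with boundary parameter $u\ge0$. Let $B,B'$ be standard Brownian motions and $G_u$ a Gamma variable of shape $u$, all independent, with $G_0=0$. By [BC23], the process
$$\mathcal H_{u,0}(x)=B(x)+\log\Big(1+G_u\int_0^xe^{B'-B}\Big)\tag{1.1}$$
is stationary. It is conjectured there to attract initial data with negative drift.

**Theorem 1.3.** Fix $u\ge0$ and $v,r>0$, and let $h_0(x)=B(x)-vx$. Let $\mathcal W(t)$ be the $1$-Wasserstein distance in $C([0,r])$ between the laws of $h_t-h_t(0)$ and $\mathcal H_{u,0}$. Then
$$\lim_{t\to\infty}\frac{\log\mathcal W(t)}{\log t}=-\frac23 .$$

#### 1.2.1. Relation to previous work

Convergence to half-space stationary measures has been proved for the log-gamma polymer [DS24] and for geometric last passage percolation [DSY26]. We know of no earlier result that identifies the rate.

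#### 1.2.2. Ideas in the proof of Theorem 1.3

Our estimates on the interval show that the mean height lags behind the stationary one by at most $Ct^{1/3}$. An exact identity writes this lag as the time integral of a monotone observable, which must therefore be within $Ct^{-2/3}$ of its stationary value.

#### 1.2.3. What is left open

We do not treat $\min(u,v)<0$. We also do not prove a matching lower bound on $d_L(t)$ for $t\gg L^{3/2}$, or the absence of cutoff.

**Outline.** Section 2 collects properties of Green's functions, and Section 3 estimates stationary solutions. Sections 4 and 5 carry out the first two steps described above. Section 6 proves Theorems 1.1 and 1.2, and Section 7 proves Theorem 1.3.

## 2. Green's functions and comparison principles

Constants $c,C$ are absolute, except in Section 7. Random initial data are independent of $\xi$. For a kernel $K$, write
$$Kf(y)=\int f(x)K(x,y)\,dx,\qquad \langle f,K,g\rangle=\int(Kf)\,g,\qquad |K|=\langle1,K,1\rangle .$$

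### 2.1. Basic properties

Let $Z^{u,v}_{s,t}(x,y)$ be the Green's function on $[0,L]$ from $(s,x)$ to $(t,y)$, and put $Z_t=Z_{0,t}$. From the same noise we build the Green's functions $Z^{\mathbb R}$ on the line, $Z^{+,u}$ on the half-line, and $Z^J$ on an interval $J$ with Dirichlet conditions. We write $Z^D=Z^{[0,L]}$.

We use the following standard facts [CS18, Par19, Par22, BC23]. The kernels are given by chaos series, satisfy the Chapman–Kolmogorov equation, and are independent over disjoint time intervals. The kernels $Z^{u,v}$, $Z^{+,u}$ and $Z^{\mathbb R}$ are continuous and strictly positive. Their law is invariant under reversing time and exchanging $x$ and $y$. Hence backward solutions have the same stationary measures as forward ones.

**Proposition 2.1.** Let $x\le x'$ and $y\le y'$. The following hold almost surely.

* **(Z1)** $Z^{u,v}$ is decreasing in $u$ and $v$, and tends to $Z^D$ as $u,v\to\infty$. Also $Z^D\le Z^{\mathbb R}$, $\ \lim_{v\to\infty}Z^{u,v}\le Z^{+,u}$, and $Z^J\le Z^{u,v}$ for $J\subset[0,L]$.
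* **(Z2)** Each kernel $K$ satisfies $K(x,y)K(x',y')-K(x,y')K(x',y)\ge0$. If $K=Z^{u,v}$ and $x,y<L/2<x',y'$, this difference is at least $Z^{[0,L/2]}(x,y)\,Z^{[L/2,L]}(x',y')$.
* **(Z3)** Let $K$ be $Z^{0,0}$ or $Z^{\mathbb R}$. On $(0,L)^2$ we have $K-Z^D\le A_0+A_L$, where
$$A_L(x,y)\,Z^D(x',y')\le K(x,y')K(x',y),$$
and $A_0$ satisfies the mirror image of this inequality.
* **(Z4)** We have
$$Z^{u,v'}_tf-Z^{u,v}_tf=\frac{v-v'}2\int_0^tZ^{u,v'}_sf(L)\,Z^{u,v}_{s,t}(L,\cdot)\,ds .$$
The same formula holds at the left wall, on the interval and on the half-line.

*Proof.* Replace $\xi$ by its averages over the cells of a fine partition of space that contains the relevant endpoints. The resulting kernels are conditional expectations of the original ones, so they converge in $L^2$ as the partition is refined. They are given by Feynman–Kac formulas with a common bulk weight. A Robin wall reflects the path and contributes $e^{-(u-1/2)\ell}$, where $\ell$ is the boundary local time. A Dirichlet wall kills the path.

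Now (Z1) is immediate, and (Z4) follows by differentiating the local time weight. Switching two paths at their first meeting shows that the difference in (Z2) is the weight of the pairs that never meet. For (Z3), let $A_0$ and $A_L$ be the weights of the paths that touch $0$ and $L$. A path from $x$ to $y$ that touches $L$ meets every path from $x'$ to $y'$ in $(0,L)$, and we switch again. All four statements pass to the limit. ∎

### 2.2. Comparison principles

Write $f\preceq f'$ if $f'/f$ is nondecreasing. Point masses are ordered by position.

**Lemma 2.2.**

* **(a)** If $f\preceq f'$, $u\le u'$ and $v\ge v'$, then $Z^{u,v}_tf\preceq Z^{u',v'}_tf'$. The analogous statement holds on the half-line.
* **(b)** If $v'<v$, then $Z_t^{u,v'}f(y)/Z_t^{u,v}f(y)$ is nondecreasing in $u$.
* **(c)** Let $v'<v$, $F=Z_t^{u,v}f$ and $F'=Z_t^{u,v'}f'$. If $f\ge f'>0$ and $F(L)\le F'(L)$, then $F(L)/F(0)\le F'(L)/F'(0)$.

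*Proof.* (a) For equal parameters this follows from (Z2). By Chapman–Kolmogorov we get, for any nonzero $\phi\ge0$,
$$Z_{s,t}(0,\cdot)\preceq Z_{0,t}\phi\preceq Z_{s,t}(L,\cdot).\tag{2.1}$$
By (Z4), lowering $v$ adds a positive mixture of the functions on the right of (2.1). Lowering $u$ adds a positive mixture of those on the left. This proves (a).

(b) It suffices to treat the approximations above, which are smooth in $v$. By (Z4),
$$-\partial_v\log Z_t^{u,v}f(y)=\tfrac12\int_0^t\rho_s(L)\,ds,$$
where $\rho_s$ is the probability density proportional to $Z_sf(\cdot)\,Z_{s,t}(\cdot,y)$. By (a) and time reversal, both factors increase with $u$ in the order $\preceq$. Hence $\rho_s(L)$ increases with $u$.

(c) Put $\lambda=F(L)/F'(L)\le1$, $\phi=f-\lambda f'\ge0$ and $A=F'-Z_t^{u,v}f'>0$. Then $F-\lambda F'=Z_t^{u,v}\phi-\lambda A$, and this vanishes at $L$. By (Z4) and (2.1), the ratio $A/Z_t^{u,v}\phi$ is nondecreasing. Therefore $F(0)\ge\lambda F'(0)$. ∎

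### 2.3. Projective diameter and total variation

For a positive kernel $K$, let
$$\Delta(K)=\sup_{x,x',y,y'}\log\frac{K(x,y)K(x',y')}{K(x,y')K(x',y)} .$$
By (Z2), the supremum for our kernels is attained at the corners of the domain. Thus $\Delta_{s,t}:=\Delta(Z^{u,v}_{s,t})$ satisfies
$$\Delta_t=\Delta_{0,t}=\log\frac{Z_t(L,L)}{Z_t(L,0)}+\log\frac{Z_t(0,0)}{Z_t(0,L)}.\tag{2.2}$$
Birkhoff's theorem [Bir57] states that $\tanh(\Delta(K)/4)$ is submultiplicative under composition of kernels. In particular, $\Delta_{s,t}$ decreases when $[s,t]$ is enlarged, and $\Delta_t\to0$ almost surely for fixed $L$.

The next lemma is a coupling by change of measure.

**Lemma 2.3.** If $\operatorname{osc}(h_0-h_0')\le a$, then the laws of $h_1-h_1(0)$ and $h'_1-h'_1(0)$ are within $\frac12(e^a-1)\sqrt L$ in total variation.

*Proof.* Normalize so that $h_0\le h_0'\le h_0+a$. These inequalities persist in time. The interpolation $\tilde Z_t=(1-t)e^{h_t}+te^{h_t'}$ solves the stochastic heat equation with noise $\xi+b$, where
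$$b=(e^{h'_t}-e^{h_t})/\tilde Z_t\in[0,e^a-1]$$
is adapted. It starts from $e^{h_0}$ and equals $e^{h'_1}$ at time $1$. By Girsanov's theorem, $\xi+b$ is a white noise under a measure with respect to which $\mathbb P$ has relative entropy at most $\frac12L(e^a-1)^2$. Pinsker's inequality concludes the proof. ∎

### 2.4. Inputs from the full line

We use four known results, in which $t\to\infty$.

* **(L1)** [ACQ11] The law of $\log Z_t^{\mathbb R}(x,y)+t/24+(x-y)^2/(2t)$ does not depend on $x,y$. It is tight after division by $t^{1/3}$.
* **(L2)** [BQS11, BCFV15] A two-sided Brownian motion with drift $\theta$ is stationary. Let $h^\theta$ be the corresponding solution. Then $h_t^0(0)$ has mean $-t/24$ and variance $O(t^{2/3})$. By shear invariance, $h^\theta_t(0)$ has the law of $\theta^2t/2+h^0_t(\theta t)$.
* **(L3)** [DZ22] Consider the continuum polymer of duration $t$ from $x$ to $y$. Under the annealed law, its maximal distance from the straight line is tight after division by $t^{2/3}$. Its quenched probability of staying in $(0,L)$ is $Z^D_t(x,y)/Z_t^{\mathbb R}(x,y)$.
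* **(L4)** [GRSS23] Let $B_\pm$ be independent two-sided Brownian motions with drifts $\pm\theta$, where $\theta>0$. Put
$$h^-=B_-,\qquad h^+(x)=B_-(x)+\log\frac{\int_{-\infty}^xe^{B_+-B_-}}{\int_{-\infty}^0e^{B_+-B_-}} .$$
Then $h^+$ is a Brownian motion with drift $\theta$, and the pair $(h^-,h^+)$ is jointly stationary.

The last sentence of (L3) follows from the chaos series, by imposing the constraint at a finite set of times and refining that set.

## 3. Stationary solutions

**Theorem 3.1** ([DGR]; see also [SY26]). For all $u,v\in\mathbb R$ and $L>0$, the measure $\mathcal P^L_{u,v}$ is the law of $W+Y$, where $W$ and $Y$ are independent. Here $W$ is a Brownian motion of variance $1/2$. With respect to the law of $W$, the law of $Y$ has density proportional to
$$e^{-2vY(L)}\Big(\int_0^Le^{-2Y}\Big)^{-u-v}.$$

In particular, $\mathcal P^L_{\theta,-\theta}$ is the law of a standard Brownian motion with drift $\theta$. Run solutions with different parameters from the same data and let $t\to\infty$. Lemma 2.2(a) then shows that the increments of $\mathcal P^L_{u,v}$ can be coupled to increase with $u$ and decrease with $v$. We call this the *monotone coupling*.

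### 3.1. Oscillations

**Lemma 3.2.** Let $L\ge4$, and let $h=W+Y$ have law $\mathcal P^L_{u,v}$.

* **(a)** If $\theta\ge L^{-1/2}$ and $u,v\ge-\theta$, then $\mathbb E\operatorname{osc}h+\mathbb E\operatorname{osc}Y\le C(\theta L+u_++v_+)$.
* **(b)** If $u,v\ge0$, then
$$\mathbb E\big[\max h-\min_{[1,L-1]}h\big]\le C\sqrt L,\qquad \mathbb E[\max h-h(0)]\le C\sqrt L+u,\qquad \mathbb E\,e^{2\operatorname{osc}_{[1,L-1]}h}\le e^{CL}.$$

*Proof.* For (b) take $\theta=L^{-1/2}$. If $u,v\le2\theta$, the monotone coupling places the increments of $h$ between those of Brownian motions with drifts $\pm2\theta$, and all the bounds follow.

Otherwise we may assume $u>2\theta$, by reflection, since the second bound in (b) is derived below for both walls. Then $u+v>0$, so the density of $Y$ is log-concave. Hargé's inequality [Har04] gives $\mathbb E\Phi(Y-\mathbb EY)\le\mathbb E\Phi(W)$ for every convex functional $\Phi$. It remains to bound the mean of $Y$.

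Following [BLD22], let $G$ be an independent Gamma variable of shape $u+v$, and put
$$U=Y+\tfrac12\log\int_0^Le^{-2Y}-\tfrac12\log G .$$
With respect to Brownian motion of variance $1/2$ started from Lebesgue measure, $U$ has density proportional to
$$\exp\Big(-2uU(0)-2vU(L)-\int_0^L e^{-2U}\Big).$$
The function $\mu=\mathbb EU$ differs from $\mathbb EY$ by a constant.

The discretizations of the law of $U$ are ferromagnetic, so it satisfies the FKG inequality. Hence $\mu$ increases when $(u,v)$ is lowered to $(2\theta,-\theta)$. For those parameters we have $U\le\operatorname{osc}Y+\frac12\log L-\frac12\log G$ and $-\mathbb E\log G\le1+1/\theta$. The first case now gives
$$\max\mu\le C\theta L .$$

Gaussian integration by parts gives $\mu'(0)=u$, $\mu'(L)=-v$ and $\mu''=-\mathbb Ee^{-2U}\le-e^{-2\mu}$. For $x\in[1,L-1]$, the function
$$\nu(y)=\log\big(\tfrac2\pi\cos\tfrac{\pi(y-x)}2\big)$$
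solves $\nu''=-e^{-2\nu}$ and tends to $-\infty$ at $x\pm1$. On a component of $\{\mu<\nu\}$, the function $\mu-\nu$ would be concave, negative, and zero at both ends, which is impossible. So $\mu\ge\log(2/\pi)>-1$ on $[1,L-1]$. By concavity, $\mu\ge-1-u_+$ on $[0,1]$ and $\mu\ge-1-v_+$ on $[L-1,L]$. These bounds and Hargé's inequality prove the lemma. ∎

### 3.2. Growth rate and variance

Let $\varphi\ge0$ be a nonzero smooth function with compact support in the interior of the domain. Itô's formula gives
$$\frac{d}{dt}\,\mathbb E\log\int e^{h_t}\varphi=\mathbb E\,\Xi(h_t),\qquad \Xi(h)=\frac{\int e^h\varphi''}{2\int e^h\varphi}-\frac{\int e^{2h}\varphi^2}{2\big(\int e^h\varphi\big)^2}.\tag{3.1}$$
We have $|\Xi(h)|\le C_\varphi e^{2\operatorname{osc}h}$, with the oscillation taken over the support of $\varphi$. All solutions to which we apply (3.1) have local oscillations with exponential moments of every order.

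So a stationary solution satisfies $\mathbb E[h_t(y)-h_0(y)]=\gamma_L(u,v)\,t$, where $\gamma_L(u,v)=\mathbb E\,\Xi(h_0)$. By (Z1), $\gamma_L$ is nonincreasing in $u$ and $v$. The functional $\Xi$ is local and is the same in every geometry. Therefore, by (L2), every stationary Brownian solution with drift $\theta$ grows at rate
$$\theta^2/2-1/24.\tag{3.2}$$

The next proof uses the Clark–Ocone method of [DGK23, CDZ25]. We need a bound that is uniform in $\theta$.

**Lemma 3.3.** Let $\theta\ge0$ and $L\ge1$, and let $h$ be stationary for $(\theta,-\theta)$. Then
$$\operatorname{Var}\big(h_t(y)-h_0(y)\big)\le C(\theta+L^{-1/2})\,t+CL .$$

*Proof.* Let $g$ be an independent Brownian motion with drift $\theta$. Put $\Gamma(h)=\mathbb E_g\log\int e^{h+g}$ and $\bar\rho_s=\mathbb E_g\big[e^{h_s+g}/\int e^{h_s+g}\big]$. Apply the Clark–Ocone formula to $\log\langle e^{h_0},Z_t,e^g\rangle$. The backward solution is stationary and independent of the past, so
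$$\Gamma(h_t)-\Gamma(h_0)=\gamma_L(\theta,-\theta)\,t+\int_0^t\!\!\int_0^L\bar\rho_s(x)\,\xi(ds,dx).$$
The quantity $\Gamma(h_t)-h_t(y)$ is a $1$-Lipschitz function of a Brownian path in the uniform norm, so its variance is at most $CL$. It remains to bound $\mathbb E\int\bar\rho^{\,2}=\mathbb E\int\rho_1\rho_2$. Here $\rho_i$ is the probability density proportional to $e^{S_i}$, where $S_i=h+g_i$ and $h,g_1,g_2$ are independent Brownian motions with drift $\theta$.

Put $\phi_i(x)=\int_0^x\rho_i-\frac12$. Shift $S_i$ in the direction $1_{[z,L]}$. Then $\log\rho_i(x)$ changes at rate $\phi_i(z)-\frac12+1_{z<x}$, whose symmetric value at $z=x$ is $\phi_i(x)$. At $z=x$, the quantity $\phi_i(x)$ changes at rate $\phi_i(x)^2-\frac14$.

Mollify the three paths with an even kernel, integrate by parts, and remove the mollification. Since $S_1$ has variance $2$ and covariance $1$ with $S_2$, we obtain
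$$\frac d{dx}\mathbb E\rho_1=\mathbb E[(2\theta+2\phi_1)\rho_1],$$
$$\frac d{dx}\mathbb E[\rho_1\phi_2]=\mathbb E\Big[\rho_1\rho_2+2\theta\rho_1\phi_2+2\rho_1\phi_1\phi_2+\rho_1\big(\phi_2^2-\tfrac14\big)\Big].$$
Now integrate over $[0,L]$, using that $\phi_i'=\rho_i$ and that $\phi_i$ runs from $-\frac12$ to $\frac12$. By exchangeability,
$$\mathbb E\int\rho_1\phi_2=\tfrac12\mathbb E\int(\phi_1\phi_2)'=0,\qquad \mathbb E\int(2\rho_1\phi_1\phi_2+\rho_1\phi_2^2)=\mathbb E\int(\phi_1^2\phi_2)'=\tfrac14 .$$
Hence $\mathbb E\rho_1(L)-\mathbb E\rho_1(0)=2\theta$, and
$$\mathbb E\int\rho_1\rho_2=\tfrac12\mathbb E[\rho_1(0)+\rho_1(L)]=\theta+\mathbb E\rho_1(0).$$
Finally, $\mathbb E\rho_1(0)=\mathbb E\big[1/\int_0^Le^{S_1}\big]$ decreases in both $\theta$ and $L$. At $\theta=0$ it equals $\mathbb E\rho_1(L)=\partial_L\mathbb E\log\int_0^Le^{S_1}$. Averaging over lengths in $[L/2,L]$ bounds it by $\frac2L(\log2+\mathbb E\operatorname{osc}S_1)\le CL^{-1/2}$. ∎

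## 4. Relaxation to height $\sqrt L$

In this section $L\ge4$ and $u,v\in[0,\sqrt L]$.

**Proposition 4.1.** There is an absolute constant $M_0$ such that, with $T_1=49M_0L^{3/2}$,
$$\mathbb P\big(\Delta_{kT_1}>M_0\sqrt L\big)\le2^{-k}\qquad\text{for all }k\ge1 .$$

We obtain this by iterating the following estimate.

**Lemma 4.2.** Let $s,A>0$, $\theta\ge L^{-1/2}$ and $\tau=4A/\theta^2$. Then
$$\mathbb P\big(\Delta_s\le A,\ \Delta_{s+\tau}>A/3\big)\le C\big(\theta L+\sqrt{\theta\tau}\big)/A .$$

*Proof.* Call an event *negligible* if its probability satisfies this bound. Let $h$ and $h'$ be stationary solutions for $(u,v)$ and $(u,-\theta)$. By Lemma 3.2(a), at any fixed time their oscillations have mean at most $C\theta L$.

Put $f'=e^{h'_s}$. Let $f$ be the multiple of $Z^{u,v}_{0,s}(L,\cdot)$ for which $\min f/f'=1$. On $\{\Delta_s\le A\}$,
$$\max\log(f/f')\le A+\operatorname{osc}h_s+\operatorname{osc}h'_s .$$
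This is at most $3A/2$ outside a negligible event.

In the next display all kernels run from $s$ to $s+\tau$. We use $v\ge0$, then Lemma 2.2(b) with $u\ge0$, and then (Z1):
$$X:=\log\frac{Z^{u,-\theta}f'(L)}{Z^{u,v}f'(L)}\ge\log\frac{Z^{u,-\theta}f'(L)}{Z^{u,0}f'(L)}\ge\log\frac{Z^{0,-\theta}f'(L)}{Z^{0,0}f'(L)}\ge\log\frac{Z^{\theta,-\theta}f'(L)}{Z^{0,0}f'(L)} .$$
In the last ratio, replace $\log f'$ by a Brownian motion with drift $\theta$ in the numerator, and by one with drift $0$ in the denominator. The error is at most a sum of oscillations, whose mean is at most $C\theta L$. After the replacement both solutions are stationary. So (3.2) and Lemma 3.3 give
$$X\ge\theta^2\tau/2-\mathcal E=2A-\mathcal E,\qquad \mathbb E|\mathcal E|\le C\big(\theta L+\sqrt{\theta\tau}\big).$$

Thus $X\ge3A/2$ outside a negligible event. Together with the bound on $f/f'$, this gives $Z^{u,v}f(L)\le Z^{u,-\theta}f'(L)$. Lemma 2.2(c) now yields
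$$\log\frac{Z_{s+\tau}^{u,v}(L,L)}{Z^{u,v}_{s+\tau}(L,0)}\le h'_{s+\tau}(L)-h'_{s+\tau}(0).$$
The right side is at most $A/6$ outside a negligible event. The mirror image of this argument bounds the second term in (2.2). ∎

*Proof of Proposition 4.1.* For $j\ge0$ put
$$A_j=3^jM_0\sqrt L,\qquad \theta_j=2^jL^{-1/2},\qquad \tau_j=4A_{j+1}/\theta_j^2=12M_0(3/4)^jL^{3/2}.$$
Since $\Delta_1<\infty$ almost surely, we can choose $n$ with $\mathbb P(\Delta_1>A_n)\le1/4$. Starting at time $1$, apply Lemma 4.2 with $A=A_{j+1}$ and $\theta=\theta_j$, for $j=n-1,\dots,0$. The total time is at most $1+48M_0L^{3/2}\le T_1$. The failure probabilities add up to at most
$$\frac14+C\sum_{j\ge0}\Big(\frac{(2/3)^j}{M_0}+\frac{6^{-j/2}}{\sqrt{M_0}}\Big).$$
This is below $1/2$ for large $M_0$, which proves the case $k=1$. For general $k$, note that $\Delta_{kT_1}$ is at most the minimum of the independent variables $\Delta_{(i-1)T_1,\,iT_1}$ for $1\le i\le k$. ∎

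## 5. Coalescence in a small window

### 5.1. On the line

**Lemma 5.1.** There is $\epsilon\in(0,1)$ such that, for all large $t$ and $r=\epsilon t^{2/3}$,
$$\mathbb P\Big(\Delta\big(Z_t^{\mathbb R}|_{[0,r]^2}\big)\le2e^{-\sqrt r}\Big)\ge0.9 .$$

*Proof.* Write $Z=Z_t^{\mathbb R}$. Take the pair $h^\pm$ from (L4) with $\theta=Kt^{-1/3}$, and put
$$q_+=\frac{Z[e^{h^+}1_{x<r}](0)}{Z[e^{h^+}](0)},\qquad q_-=\frac{Z[e^{h^-}1_{x>0}](r)}{Z[e^{h^-}](r)} .$$
These have the same law, by reflection. Also
$$\log q_+\le\theta r+\log Z[e^{h^+-\theta x}](0)-\log Z[e^{h^+}](0).$$
By (L2), for $K\ge1$ the right side is at most $(K-K^2/2+C\sqrt K)\,t^{1/3}$ with probability at least $0.99$. Fix $K$ so large that this bound is at most $-t^{1/3}$.

By (Z2),
$$\frac{Z(r,r)}{Z(r,0)}\le\frac{Z[e^{h^+}1_{x\ge r}](r)}{Z[e^{h^+}1_{x\ge r}](0)}\le\frac{e^{h^+_t(r)-h^+_t(0)}}{1-q_+},\qquad \frac{Z(0,r)}{Z(0,0)}\ge(1-q_-)\,e^{h^-_t(r)-h^-_t(0)} .$$
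So with probability at least $0.98$, the diameter is at most $4e^{-t^{1/3}}$ plus the increment of $h_t^+-h_t^-$ over $[0,r]$.

By (L4) and Dufresne's identity, this increment has the law of $\log(1+G\mathcal I)$. Here $\mathcal I=\int_0^re^{B_+-B_-}$, and $G$ is an independent Gamma variable of shape $2\theta$. For $a\ge0$ and $\theta\le1/2$ we have $\mathbb P(G>e^{-a})\le C\theta(1+a)$. Therefore
$$\mathbb P\big(G\mathcal I>e^{-\sqrt r}\big)\le C\theta(\sqrt r+\theta r)=C(K\sqrt\epsilon+K^2\epsilon).$$
Choose $\epsilon$ so that this is at most $0.08$. ∎

### 5.2. On the interval

In this subsection $t=\delta L^{3/2}$, so that $t^{1/3}=\delta^{1/3}\sqrt L$ and $t^{2/3}=\delta^{2/3}L$. An event holds *with high probability* if its probability tends to $1$ as first $L\to\infty$ and then $\delta\to0$. This is meant uniformly in $u,v\ge0$ and in the deterministic points involved.

**Lemma 5.2.** Fix $\eta>0$. Let $x,y\in[L/16,15L/16]$ satisfy $|x-y|\le t^{2/3}$, and let $J$ be a unit interval containing $y$. With high probability, each of
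$$Z_t^D(x,y),\qquad Z_t^D1_J(y),\qquad \langle1_J,Z_t^D,1_J\rangle$$
is at least $e^{-t/24-\eta\sqrt L}$.

*Proof.* By (L3), $Z^D_t(x,y)\ge\frac12Z_t^{\mathbb R}(x,y)$ with high probability, and (L1) gives the first bound. For the integrals, apply the first bound with $\eta/2$ at each point. By Fubini's theorem and Markov's inequality, with high probability it holds on at least half of the domain of integration. ∎

**Lemma 5.3.** Fix $H\in\mathbb R$ and $\eta>0$. Let $h$ solve the equation with $u,v\ge0$ and $h_0(x)=B(x)+Hx/\sqrt L$. For $y\in[L/8,7L/8]$, with high probability
$$|h_t(y)-h_0(y)+t/24|\le\eta\sqrt L .$$

*Proof.* The law of $h_0$ has a density with respect to Wiener measure whose $L^2$ norm is $e^{H^2/2}$. So we may take $H=0$. The lower bound follows from $Z^{u,v}\ge Z^D$ and Lemma 5.2.

For the upper bound we may take $u=v=0$, by (Z1). Put $X=(h_t(y)-h_0(y)+t/24)/\sqrt L$. By (3.2) and Lemma 3.3, $\mathbb EX=0$ and $\mathbb EX^2\le C$. The negative part $X_-$ tends to $0$ in probability by the lower bound, and hence in $L^1$. So $\mathbb E|X|=2\mathbb EX_-\to0$. ∎

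**Proposition 5.4.** There are absolute constants $\delta,c,M_1>0$ with the following property. Let $t=\delta L^{3/2}$, $r=\epsilon t^{2/3}$ and $I=[L/2,L/2+r]$, and let $J$ be the unit interval at the centre of $I$. For large $L$ and all $u,v\ge0$, with probability at least $1/2$,
$$\Delta\big(Z_t^{u,v}|_{I\times I}\big)\le e^{-c\sqrt L},\qquad |Z_t^{u,v}|\le e^{-t/24+M_1\sqrt L},\qquad \langle1_J,Z_t^{u,v},1_J\rangle\ge e^{-t/24-\sqrt L}.$$

*Proof.* The third bound is Lemma 5.2. For the second, let $h$ be stationary for $(0,0)$. Then
$$|Z_t^{u,v}|\le|Z_t^{0,0}|\le Le^{\max h_t-\min h_0}.\tag{5.1}$$
By Lemma 5.3, the second bound holds with probability at least $0.9$ if $M_1$ is large.

For the first bound we begin with an estimate away from the diagonal. Let $x,y\in[L/8,7L/8]$ satisfy $|x-y|\ge L/8$, and let $K$ be $Z_t^{0,0}$ or $Z_t^{\mathbb R}$. We claim that with high probability
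$$K(x,y)\le e^{-t/24-5\sqrt L}.\tag{5.2}$$
For $Z^{\mathbb R}$ this follows from (L1).

For $Z^{0,0}$, start a solution $h$ at time $1$ from $h_1(z)=B(z)+Hz/\sqrt L$. Average $K(x,y)$ over the noise in the time interval $[0,1]$. The result is at most
$$e^{h_t(y)}\sup_z\,p_1(x,z)e^{-h_1(z)},$$
where the Robin heat kernel satisfies $p_1(x,z)\le Ce^{-(x-z)^2/4}$. By Markov's inequality, $\log K(x,y)$ is at most $h_t(y)-h_1(x)$ plus a tight term. Lemma 5.3 then gives, with high probability,
$$\log K(x,y)\le-t/24+B(y)-B(x)+H(y-x)/\sqrt L+\sqrt L .$$
Choosing $|H|$ arbitrarily large, with $H(y-x)<0$, proves (5.2).

Now let $x$ and $y$ be endpoints of $I$. Apply (Z3) with $x'=y'=3L/4$, and its mirror image with $x'=y'=L/4$. By (5.2) and Lemma 5.2, with high probability
$$Z_t^D(x,y)\le K(x,y)\le\big(1+e^{-\sqrt L}\big)Z_t^D(x,y)$$
for both choices of $K$. Recall that $Z^D\le Z^{u,v}\le Z^{0,0}$. So $\log Z_t^{u,v}$ and $\log Z_t^{\mathbb R}$ differ by at most $e^{-\sqrt L}$ at the four corners of $I\times I$.

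Fix a small $\delta$ and apply Lemma 5.1. Since $r=\epsilon\delta^{2/3}L$, the first bound follows. ∎

## 6. Proof of Theorems 1.1 and 1.2

Unless stated otherwise, $u,v\in[0,\sqrt L]$ and $Z=Z^{u,v}$.

### 6.1. Forcing all polymers through the window

**Proposition 6.1.** There are absolute constants $C_0,c,p_0>0$ such that, for all large $L$,
$$\mathbb P\big(\Delta_{C_0L^{3/2}}\le e^{-c\sqrt L}\big)\ge p_0 .$$

*Proof.* Take $t,I,J$ from Proposition 5.4. By Lemma 3.2(a) we can fix $M\ge\max(M_0,M_1,3)$ such that $\mathbb P\big(\operatorname{osc}Y\le(M-2)\sqrt L\big)\ge1/2$. Let $\psi$ be the triangular function supported on $I$ with maximum $1$, and put $\Psi=20M\sqrt L\,\psi$.

The interval $I/L$ does not depend on $L$. So, by Brownian scaling, $\mathbb P(\|W-\Psi\|_\infty\le\sqrt L)$ equals a constant $2p>0$. Since $W$ and $Y$ are independent, a stationary solution $h$ satisfies, at each time $T$,
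$$\mathbb P\big(\operatorname{osc}(h_T-\Psi)\le M\sqrt L\big)\ge p .$$

Choose $k$ with $2^{-k}\le p/2$, and set $T=kT_1$. By Proposition 4.1, with probability at least $p/2$ this event holds together with $\Delta_T\le M\sqrt L$. In that case the two functions $f_i=Z_{0,T}(i,\cdot)$, $i\in\{0,L\}$, can each be multiplied by a constant so that
$$e^{\Psi}\le f_i\le e^{\Psi+2M\sqrt L}.\tag{6.1}$$
The event that such a normalization exists depends only on the noise in $[0,T]$. By time reversal, with probability at least $p/2$ the same is true of $g_j=Z_{T+t,\,2T+t}(\cdot,j)$, $j\in\{0,L\}$.

Let $K=Z_{T,T+t}$. The three time blocks are independent. So with probability at least $p^2/8$, the bound (6.1) holds for all $f_i$ and $g_j$, and $K$ satisfies the conclusions of Proposition 5.4. We work on this event.

Up to the normalizing constants, which cancel in (2.2), we have $Z_{2T+t}(i,j)=\langle f_i,K,g_j\rangle$. Outside $I\times I$ we have $\psi(x)+\psi(y)\le1$. The contribution of that region is therefore at most
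$$e^{24M\sqrt L}|K|\le e^{-t/24+25M\sqrt L}.$$
On $J$ we have $\psi\ge3/4$, so the contribution of $I\times I$ is at least $e^{-t/24+(30M-1)\sqrt L}$.

Thus restricting $K$ to $I\times I$ changes each $\log\langle f_i,K,g_j\rangle$ by at most $e^{-\sqrt L}$. After the restriction, the logarithmic cross-ratio of these four numbers is at most $\Delta(K|_{I\times I})$. Hence $\Delta_{2T+t}\le e^{-c\sqrt L}+2e^{-\sqrt L}$. ∎

*Proof of Theorem 1.2(1).* The interval $[0,t]$ contains $n=\lfloor t/(C_0L^{3/2})\rfloor$ disjoint blocks of length $C_0L^{3/2}$. By Chernoff's bound, at least $p_0n/2$ of them satisfy the event in Proposition 6.1, except with probability $e^{-p_0n/8}$. Birkhoff's theorem then gives $\tanh(\Delta_t/4)\le e^{-cp_0n\sqrt L/2}$, which proves the claim. ∎

*Proof of Theorem 1.1(1).* Run an arbitrary solution and a stationary one with the same noise until time $t\ge CL^{3/2}$, and then apply Lemma 2.3. This gives
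$$d_L(t+1)\le\mathbb P\big(\Delta_t>e^{-ct/L}\big)+\sqrt L\,e^{-ct/L}\le2e^{-ct/L^{3/2}} .$$
Smaller times are covered by increasing the constant $C$. ∎

*Proof of Theorem 1.1(2) and Theorem 1.2(2).* By Lemma 3.2(a), there is $M'$ such that the event $\{h(3L/4)-h(L/4)>M'\sqrt L\}$ has stationary probability at most $\varepsilon/2$. Start from $B+Hx/\sqrt L$, with $H$ large. By Lemma 5.3, if $\delta$ is small, this event has probability at least $1-\varepsilon/2$ at time $\delta L^{3/2}$. This proves Theorem 1.1(2).

For Theorem 1.2(2), apply Lemma 5.3 at $y=L/4$ and $y=3L/4$ to the two solutions with $H=0$ and $H=4$, using the same $B$. ∎

### 6.2. The cost of confinement

**Proposition 6.2.** For $L\ge4$, all $u,v\in\mathbb R$ and all $t>0$,
$$\gamma_L(u,v)\ge-\frac1{24}-\frac CL,\qquad \mathbb E\log|Z_t^D|\ge-\frac t{24}-\frac{Ct}L-C\sqrt L .$$

*Proof.* Put $e(L)=-\frac1{24}-\inf_{u\ge0}\gamma_L(u,u)$, which is nonnegative by (3.2). By (3.1) and the last bound in Lemma 3.2(b), $e(L)$ is bounded on bounded subsets of $[4,\infty)$.

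Let $h$ be stationary for $(u,u)$, with $u\ge0$. Then $|Z^{u,u}_t|\ge\exp\big(\min_{[1,L-1]}h_t-\max h_0\big)$. Take expectations of logarithms, use Lemma 3.2(b), and let $u\to\infty$. This gives
$$\mathbb E\log|Z_t^D|\ge-t/24-e(L)\,t-C\sqrt L.\tag{6.2}$$
It remains to prove that $e(L)\le C/L$.

Let $J_1=[L/4,L/2]$ and $J_2=[L/2,3L/4]$, and put $X_i=\log|Z_t^{J_i}|+t/24$. These two variables are independent. We have $\int e^{h_t}\ge e^{\min_{[1,L-1]}h_0}|Z_t^{J_i}|$ for $i=1,2$. Lemma 3.2(b) therefore gives
$$\big(\gamma_L(u,u)+\tfrac1{24}\big)\,t\ge\mathbb E\max(X_1,X_2)-C\sqrt L .$$

By Lemma 5.2, applied to an interval of length $L/4$, we can fix $\delta$ so that $\mathbb P(X_1<-\sqrt L)\le1/8$ for $t=\delta L^{3/2}$ and all large $L$. On that event we bound the maximum below by $X_2$, and otherwise by $X_1$. Independence and (6.2) give
$$\mathbb E\max(X_1,X_2)\ge-\tfrac18e(L/4)\,t-C\sqrt L .$$
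Hence $e(L)\le C/L+\frac18e(L/4)$ for all large $L$. Iterating this inequality shows that $Le(L)$ is bounded. ∎

*Proof of Theorem 1.2(3).* Put $\sigma_t=\tanh(\Delta_t/4)$. Then $1-e^{-\Delta_t}\le4\sigma_t$. By (Z2), for $x,y<L/2<x',y'$,
$$Z_t^{[0,L/2]}(x,y)\,Z_t^{[L/2,L]}(x',y')\le4\sigma_t\,Z_t(x,y)\,Z_t(x',y').$$
Integrating over all four variables gives
$$|Z_t^{[0,L/2]}|\,|Z_t^{[L/2,L]}|\le4\sigma_t|Z_t|^2 .$$
By (5.1) and (3.2), $\mathbb E\log|Z_t|\le-t/24+C\sqrt L$. Proposition 6.2 now gives
$$\mathbb E[-\log\sigma_t]\le Ct/L+C\sqrt L .$$

The process $-\log\sigma_t$ is nondecreasing, and it is superadditive by Birkhoff's theorem. By Kingman's theorem, $-t^{-1}\log\sigma_t$ converges almost surely to a constant $\kappa\le C/L$. Part (1) gives $\kappa\ge c/L$. Since $\Delta_t\to0$, we may replace $\sigma_t$ by $\Delta_t$ in the limit. ∎

## 7. Proof of Theorem 1.3

Constants may now depend on the fixed parameters. Let $\mathcal H_t$ be the stationary solution started from (1.1), built with the same $B$ and the same noise as $h$.

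Since $\mathcal H_0-h_0$ is nondecreasing, Lemma 2.2(a) shows that
$$D_t(x)=\big[\mathcal H_t(x)-\mathcal H_t(0)\big]-\big[h_t(x)-h_t(0)\big]$$
is nondecreasing in $x$. Consequently $\mathcal W(t)=\mathbb ED_t(r)$.

The law of $h_0$ is stationary for the boundary parameter $-v<u$ [BC23]. By Lemma 2.2(a), the increments of $h_t$ therefore dominate those of $h_0$ in law. By the Markov property, they increase stochastically with $t$. So $\mathcal W$ is nonincreasing, and local oscillations of $h_t$ have exponential moments of every order, bounded uniformly in $t$.

The increment over $[x,x+r]$ of the logarithm in (1.1) tends to $0$ in probability as $x\to\infty$, and has bounded exponential moments. Apply (3.1) with $\varphi$ translated to infinity. It shows that $\mathcal H$ grows at rate $-1/24$. Hence $\mathbb E\,\Xi(\mathcal H)=-1/24$ for every $\varphi$.

Fix $w>0$, to be chosen large, and let $g$ be an independent Brownian motion with drift $-w$. Put
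$$\Gamma(h)=\mathbb E_g\log\int_0^\infty e^{h+g},\qquad R(h)=\mathbb E_g\frac{e^{h(0)}}{\int_0^\infty e^{h+g}},\qquad a(t)=-\frac t{24}-\mathbb Eh_t(0).$$
By the bounds on increments above, both $\mathbb E\Gamma(h_t)$ and $\mathbb E\log\int e^{h_t}\varphi$ differ from $\mathbb Eh_t(0)$ by a bounded amount.

**Lemma 7.1.** For large $t$, $\ ct^{1/3}\le a(t)\le Ct^{1/3}$.

*Proof.* For the upper bound, put $L=t^{2/3}$ and $K=Z_t^{u,V}$ with $V\ge0$. Let $f_1,f_2$ be the exponentials of two independent samples of $\mathcal P^L_{u,V}$. Let $\chi(x)=e^{-(u+v+w+1)x}$. Since $\chi f_i\preceq f_i$, (Z2) gives
$$\langle\chi f_1,K,\chi f_2\rangle\,\langle f_1,K,f_2\rangle\ge\langle\chi f_1,K,f_2\rangle\,\langle f_1,K,\chi f_2\rangle .$$
In each bracket except the first, at least one argument is stationary. Therefore
$$\mathbb E\log\langle\chi f_1,K,\chi f_2\rangle\ge\gamma_L(u,V)\,t+2\,\mathbb E\log\int\chi f_1f_2-\mathbb E\log\int f_1f_2 .$$
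By Proposition 6.2 and Lemma 3.2(b), this is at least $-t/24-Ct^{1/3}$, uniformly in $V$.

By the monotone coupling, each $\log f_i$ lies below a Brownian motion with drift $u$. So $\sup\log(\chi f_1/e^{h_0})$ and $\sup\log(\chi f_2/e^g)$ have bounded means, and we may replace $\chi f_1$ and $\chi f_2$ by $e^{h_0}$ and $e^g$. Letting $V\to\infty$ and using (Z1) gives $\mathbb E\Gamma(h_t)\ge-t/24-Ct^{1/3}$.

For the lower bound we may take $u=0$, since $Z^{+,u}$ decreases in $u$. We use two known results for this value.

* [BBCW18, Par19] The variable $t^{-1/3}\big(\log Z_t^{+,0}(0,0)+t/24\big)$ converges in law to a positive multiple of the GOE Tracy–Widom distribution, whose mean is negative.
* [GT24] The solution $\mathcal H_t(0)$ started from $B$ has variance at most $Ct^{2/3}$.

Let $\hat g$ be the increment process at time $0$ of a stationary backward solution. It is a standard Brownian motion independent of $h_0$. By (Z2), $Z^{+,0}_t(x,0)\le Z^{+,0}_t(0,0)\,e^{\hat g(x)}$. Hence
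$$h_t(0)\le\log Z_t^{+,0}(0,0)+\log\int_0^\infty e^{h_0+\hat g},$$
and the last term is tight. Also $h_t(0)\le\mathcal H_t(0)$, so the positive part of $t^{-1/3}(h_t(0)+t/24)$ is uniformly integrable. Fatou's lemma gives $\liminf t^{-1/3}a(t)>0$. ∎

*Upper bound on $\mathcal W$.* The law of $g$ is stationary for the boundary parameter $-w$, with growth rate $w^2/2-1/24$. Use (Z4) to differentiate $\log\langle e^{h_s},Z^{+,-w}_{s,t},e^g\rangle$ in $s$, and take expectations. This gives
$$\mathbb E\Gamma(h_t)-\mathbb E\Gamma(h_0)=\Big(\frac{w^2}2-\frac1{24}\Big)t-\frac{u+w}2\int_0^t\mathbb ER(h_s)\,ds .$$
Subtracting this from the same identity for $\mathcal H$, we obtain
$$\frac{u+w}2\int_0^t\big[\mathbb ER(h_s)-\mathbb ER(\mathcal H)\big]\,ds=a(t)+O(1).$$
The functional $R$ decreases when increments increase, so the integrand is nonnegative and nonincreasing in $s$. By Lemma 7.1,
$$\mathbb ER(h_t)-\mathbb ER(\mathcal H)\le Ct^{-2/3}.$$

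Let $\mathcal I$ and $\mathcal I'$ be the integrals of $e^{\mathcal H_t-\mathcal H_t(0)+g}$ over $[0,\infty)$ and over $[r,r+1]$. Put $\omega=\mathcal I'/\mathcal I^2$. Since $D_t$ is nonnegative and nondecreasing,
$$\mathbb E\big[\omega\,(1-e^{-D_t(r)})\big]\le\mathbb ER(h_t)-\mathbb ER(\mathcal H)\le Ct^{-2/3}.$$
The law of $\omega$ does not depend on $t$. For any $p$, formula (1.1) shows that $\mathbb E\omega^{-p}<\infty$ once $w$ is large enough. Hölder's inequality gives
$$\mathbb E\big[1-e^{-D_t(r)}\big]\le C_p\,t^{-\frac23\cdot\frac p{p+1}}.$$
All moments of $D_t(r)$ are bounded uniformly in $t$. A second use of Hölder's inequality gives $\mathcal W(t)\le C_\eta t^{-2/3+\eta}$ for every $\eta>0$.

*Lower bound on $\mathcal W$.* Take $\varphi$ supported in $(0,r)$. Differentiating $\Xi$ along the segment from $h_s$ to $\mathcal H_s$ gives
$$|\Xi(h_s)-\Xi(\mathcal H_s)|\le C\,D_s(r)\exp\big(2\operatorname{osc}_{[0,r]}h_s+2\operatorname{osc}_{[0,r]}\mathcal H_s\big).$$
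By Hölder's inequality, $|\mathbb E\,\Xi(h_s)+1/24|\le C_\eta\mathcal W(s)^{1-\eta}$ for every $\eta\in(0,1)$.

By Lemma 7.1 we can fix $K$ such that $a(Kt)-a(t)\ge2t^{1/3}$ for large $t$. Then (3.1) and the monotonicity of $\mathcal W$ give
$$t^{1/3}\le-\int_t^{Kt}\Big(\mathbb E\,\Xi(h_s)+\frac1{24}\Big)ds\le C_\eta Kt\,\mathcal W(t)^{1-\eta}.$$
Since $\eta$ is arbitrary, this completes the proof of Theorem 1.3. ∎
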